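\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\del}{\partial}
\newcommand{\bs}[1]{\boldsymbol{#1}}
\newcommand{\hl}{(-\Delta)^{\frac 1 2}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\av}[1]{\left\langle #1 \right\rangle}

\title[Singular half-harmonic flows into spheres]{Singular half-harmonic flows into spheres: finite time blow-up in supercritical dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the half-harmonic heat flow from $\R^n$ into $\Sp^m$ blows up in finite time for all $n,m\ge 2$, starting from smooth data of arbitrarily small energy that are constant outside a ball. Smooth data of any size with values in a closed hemisphere give rise to global solutions, and the hemisphere cannot be enlarged by an amount independent of the dimension.
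\end{abstract}

\maketitle

\section{Introduction}

We study maps $\bs u:\R^n\times[0,T)\to\Sp^m\subset\R^{m+1}$ evolving by the half-harmonic heat flow
\begin{equation}\label{eq:HHHF}
\del_t\bs u+\hl\bs u=\big(\bs u\cdot\hl\bs u\big)\,\bs u .
\end{equation}
This is the $L^2$ gradient flow of the energy
\[
E(\bs u)=\frac12\|\bs u\|_{\dot H^{\frac12}}^2 .
\]
For $m=2$ it is also the overdamped limit $\lambda\to\infty$ of the fractional Landau-Lifshitz-Gilbert equation
\begin{equation}\label{eq:HLLG}
\del_t\bs u=\bs u\times\hl\bs u+\lambda\,\bs u\times\big(\bs u\times\hl\bs u\big).
\end{equation}
We shall work with the integral representation
\[
\hl f(x)=\mathrm{p.v.}\int_{\R^n}\big(f(x)-f(y)\big)K(x-y)\,dy,\qquad K(x)=\frac{\gamma_n}{|x|^{n+1}},
\]
where $\gamma_n>0$ is a dimensional constant. For maps of unit length it identifies the Lagrange multiplier $\bs u\cdot\hl\bs u$ with the nonnegative density
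\begin{equation}\label{eq:density}
e(x)=\frac12\int_{\R^n}|\bs u(x)-\bs u(y)|^2K(x-y)\,dy .
\end{equation}
The dilation $\bs u(x/\mu,t/\mu)$ preserves \eqref{eq:HHHF} and multiplies the energy by $\mu^{n-1}$. The flow is therefore energy critical for $n=1$ and supercritical for $n\ge2$.

Global weak solutions were constructed in \cite{PuGuo,SchikorraSireWang}. Melcher and Sakellaris \cite{MS} obtained global strong solutions of \eqref{eq:HHHF} and \eqref{eq:HLLG} for $n\le3$ and data that are small in the critical norm $\dot H^{\frac n2}$. Koch and Melcher \cite{KochMelcher} extended the small data theory of \eqref{eq:HHHF} to all dimensions and to rougher data. For large data, most work concerns $n=1$. Wettstein \cite{Wettstein} and Struwe \cite{Struwe24} developed a bubbling analysis, and Struwe asked for examples of finite time singularities. Sire, Wei and Zheng \cite{SWZ} constructed solutions with $n=m=1$ that blow up in infinite time, and conjectured that half-harmonic flows do not blow up in finite time. To our knowledge, no finite time singularity of \eqref{eq:HHHF} from smooth data has been exhibited in any dimension.

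This is in contrast with the harmonic map heat flow, for which such singularities were found by Coron and Ghidaglia \cite{CoronGhidaglia}, Chen and Ding \cite{ChenDing}, Chang, Ding and Ye \cite{CDY} and Grotowski \cite{Grotowski}. They also occur for the harmonic map flow with free boundary \cite{ChenLin,SWZ2}. That flow has the same equilibria as \eqref{eq:HHHF}, but it corresponds to the operator $(\del_t-\Delta)^{\frac12}$ and has the usual parabolic scaling, see \cite{HSSW,DHSW}.

Here we show that \eqref{eq:HHHF} does form singularities in every supercritical dimension. For $Q\in\Sp^m$ we let
\[
H^\infty_Q(\R^n;\Sp^m)=\big\{\bs u:\R^n\to\Sp^m:\ \bs u-Q\in H^s(\R^n)\text{ for all }s\ge0\big\}.
\]
Initial data in this class generate a unique smooth solution on a maximal time interval $[0,T^*)$, see Proposition \ref{prop:local}.

\begin{theorem}\label{thm:blowup}
Let $n,m\ge2$, $Q\in\Sp^m$ and $\eps>0$. There exists $\bs u_0\in C^\infty(\R^n;\Sp^m)$ with
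\[
\bs u_0(x)=Q\quad\text{for }|x|\ge\eps\qquad\text{and}\qquad E(\bs u_0)<\eps
\]
such that the solution of \eqref{eq:HHHF} with $\bs u(0)=\bs u_0$ has lifespan $T^*<\eps$. Moreover
\begin{equation}\label{eq:serrin}
\int_0^{T^*}\|\nabla\bs u(t)\|_{L^{2n}}^2\,dt=\infty .
\end{equation}
\end{theorem}

The strong solutions of \cite{MS} satisfy $\nabla\bs u\in L^2_t\dot H^{\frac{n-1}2}_x\subset L^2_tL^{2n}_x$. By \eqref{eq:serrin} and uniqueness, no such solution exists globally for these data. For the heat flow in dimensions $n=2,3$, the smallness assumption of \cite{MS} can therefore not be dropped. By scaling, it cannot be replaced by smallness in $\dot H^s$ for any $0\le s<\frac n2$ either.

For the simplest topologically nontrivial maps, no condition on size or concentration is needed.

\begin{theorem}\label{thm:degree}
Let $n=m\ge2$, let $Q$ be the south pole, and let $\bs u_0\in H^\infty_Q(\R^n;\Sp^n)$ be of the form
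\[
\bs u_0(x)=\Big(\frac{x}{|x|}\sin h_0(|x|),\ \cos h_0(|x|)\Big)\quad\text{with}\quad 0\le h_0\le\pi,\quad h_0(0)=0 .
\]
Then $T^*<\infty$.
\end{theorem}

The third result identifies the condition on the range of the data that excludes singularities in all dimensions.

\begin{theorem}\label{thm:hemisphere}
{\rm(i)} Let $n,m\ge1$ and let $\bs u_0\in H^\infty_Q(\R^n;\Sp^m)$ satisfy $\bs u_0\cdot Q\ge0$. Then $T^*=\infty$, the gradient $\nabla\bs u$ is bounded on $\R^n\times[0,\infty)$, and
\[
\|\bs u(t)-Q\|_{L^\infty}\lesssim t^{-\frac n2}\|\bs u_0-Q\|_{L^2}.
\]

{\rm(ii)} For every $\eps>0$ there is $d_0$ such that, for all $n,m\ge d_0$, the data in Theorem \ref{thm:blowup} can be chosen with $\bs u_0\cdot Q\ge-\eps$.
\end{theorem}

Part (i) is a nonlocal counterpart of Jost's theorem on flows into geodesic balls \cite{Jost}. Its proof adapts the classical device of dividing $|\nabla\bs u|$ by the height function, cf. \cite{Choi}. Elliptic fractional systems with small range are treated in \cite{CaffarelliDavila}. Our blow-up results do not cover $n=1$, the target $\Sp^1$, or equation \eqref{eq:HLLG} with finite damping, and we do not determine the blow-up rate.

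The proofs for the harmonic map heat flow rest on an integral identity, such as Struwe's monotonicity formula \cite{Struwe88}, or on a comparison principle for the polar angle $h$ of an equivariant map. We know of no monotonicity formula for \eqref{eq:HHHF}. The usual comparison argument breaks down as well, since the force which a point $y$ exerts on a point $x$ need not be monotone in $h(y)$ once $|h(x)-h(y)|>\frac\pi2$. By Theorem \ref{thm:hemisphere}, such pairs of points cannot be avoided.

Our main observation is that comparison nevertheless holds for one class of barriers, namely those with
\begin{equation}\label{eq:pinching}
\arctan\frac{2r}{\ell}\le\bar h\le2\arctan\frac r\ell ,
\end{equation}
where $r$ is the distance to the symmetry axis and $\ell$ is a length scale. After averaging over rotations, a map that touches such a barrier from above feels at least the force that the barrier feels. The upper bound in \eqref{eq:pinching} is the inverse stereographic projection, on which the subsolutions of \cite{CDY} are also based. We show that a deformation of this map is a self-similarly collapsing subsolution. To localize it along the axis, we let $\ell$ grow quadratically in space. The averaging inequality behind the comparison is an equality for the kernel of $\R^3$ with planar rotations. In higher dimensions we therefore let the barrier collapse onto a sphere of codimension three, which produces only a bounded error.

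Section \ref{sec:local} contains the local theory. The barrier is constructed in Section \ref{sec:barrier}, and the comparison argument is given in Section \ref{sec:contact}. The theorems are proved in Section \ref{sec:proof}. Auxiliary inequalities are collected in Appendix \ref{appendix}.

\section{Uniqueness and continuation}\label{sec:local}

Let $S_t=\exp(-t\hl)$ be the Poisson semigroup. Its kernel is $\gamma_nt\,(t^2+|x|^2)^{-\frac{n+1}2}$.

\begin{proposition}\label{prop:local}
For $\bs u_0\in H^\infty_Q(\R^n;\Sp^m)$ there is a unique maximal solution of \eqref{eq:HHHF} with $\bs u(0)=\bs u_0$ and $\bs u-Q\in C^\infty([0,T^*);H^s)$ for all $s$. If $T^*<\infty$, then $\nabla\bs u$ is unbounded and \eqref{eq:serrin} holds.

If $\bs v$ is any solution on a finite interval $[0,T]$ with $\bs v(0)=\bs u_0$ and
\[
\bs v-Q\in H^1(\R^n\times(0,T)),\qquad\nabla\bs v\in L^2((0,T);L^{2n}(\R^n)),
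\]
then $T<T^*$ and $\bs v=\bs u$.
\end{proposition}

\begin{proof}
We first solve $\del_t\bs u+\hl\bs u=e\bs u$ with $e$ given by \eqref{eq:density}, ignoring the constraint. Let $s>\frac n2+1$ be an integer. By \eqref{eq:product}, the map $\bs u-Q\mapsto e\bs u$ is a continuous polynomial from $H^{s+\frac12}$ to $H^s$, and
\[
\|e\bs u\|_{H^s}\le C\big(\|\bs u\|_{W^{1,\infty}}\big)\,\|\bs u-Q\|_{H^{s+\frac12}} .
\]
The norm of $S_t:H^s\to H^{s+\frac12}$ is $O(1+t^{-\frac12})$. Hence Duhamel's formula and the contraction principle give a unique local solution. By the singular Gronwall inequality its $H^{s+\frac12}$ norm stays finite as long as $\|\bs u\|_{W^{1,\infty}}$ is bounded. In particular the lifespan does not depend on $s$. Since $\hl|\bs u|^2=2\bs u\cdot\hl\bs u-2e$, we have
\[
\big(\del_t+\hl\big)\big(|\bs u|^2-1\big)=2e\,\big(|\bs u|^2-1\big).
\]
Thus $|\bs u|=1$, and $\bs u$ solves \eqref{eq:HHHF}.

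Suppose that $T^*<\infty$ and that the integral in \eqref{eq:serrin} is finite. Since $e\le|\hl\bs u|$, the boundedness of the Riesz transforms gives $e\in L^2((0,T^*);L^{2n})$. The derivative $\bs f=\del_j\bs u$ is orthogonal to $\bs u$ and satisfies
\begin{equation}\label{eq:derivative}
\del_t\bs f+\hl\bs f=e\bs f+(\del_je)\,\bs u .
\end{equation}
We use the multiplier $|\bs f|^{p-2}\bs f$ with $p\ge2$ and set $g=|\bs f|^{\frac p2}$. By \eqref{eq:SV} and \eqref{eq:GN},
\[
\frac1p\frac d{dt}\|g\|_{L^2}^2+c_p\|g\|_{\dot H^{\frac12}}^2\le\int_{\R^n}e\,g^2\,dx\lesssim\|e\|_{L^{2n}}\|g\|_{L^2}\|g\|_{\dot H^{\frac12}} .
\]
Gronwall's inequality with $p=4n$ bounds $\bs u$ in $C^{\frac34}$, so $e$ is bounded. The same inequality now gives $\frac d{dt}\|\bs f\|_{L^p}\le\|e\|_{L^\infty}\|\bs f\|_{L^p}$ for all $p$. Hence $\nabla\bs u$ is bounded, a contradiction.

For the last claim we argue as in \cite[Proposition 1]{MS}. Let $\tilde e=\bs v\cdot\hl\bs v$. Since both maps have unit length,
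\[
\frac12\frac d{dt}\|\bs u-\bs v\|_{L^2}^2+\|\bs u-\bs v\|_{\dot H^{\frac12}}^2=\frac12\int_{\R^n}(e+\tilde e)\,|\bs u-\bs v|^2\,dx .
\]
By \eqref{eq:GN} and Gronwall's inequality, $\bs v=\bs u$ for $t<\min\{T,T^*\}$. Then \eqref{eq:serrin} excludes $T\ge T^*$.
\end{proof}

Every component of $\bs u$ solves the same linear equation with the nonnegative potential $e$. This gives the following lower bounds.

\begin{lemma}\label{lemma:linear}
Let $\bs u$ be the solution from Proposition \ref{prop:local}.

{\rm(i)} If $\bs u_0\cdot Q\ge0$, then $\bs u(t)\cdot Q\ge S_t(\bs u_0\cdot Q)$.

{\rm(ii)} Suppose that $u_1$ is odd in $x_1$, that $e$ is even in $x_1$, and that $u_1(0)\ge0$ on $\{x_1>0\}$. Then $u_1(t)/x_1\ge S_tu_1(0)/x_1$. If $u_1(0)\not\equiv0$ and $t>0$, the right-hand side is strictly positive on $\R^n$, including the hyperplane $x_1=0$.
\end{lemma}

\begin{proof}
The potential $e$ is bounded on compact time intervals. Iterating Duhamel's formula therefore expresses each component $f$ of $\bs u$ as a convergent series with first term $S_tf(0)$. In case (i) all terms are nonnegative. In case (ii) the same holds on $\{x_1>0\}$. Indeed, on odd functions $S_t$ acts with the kernel
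\[
\gamma_nt\Big[\big(t^2+|x-y|^2\big)^{-\frac{n+1}2}-\big(t^2+|x-y|^2+4x_1y_1\big)^{-\frac{n+1}2}\Big],\qquad x_1,y_1>0 .
\]
This kernel, divided by $x_1$, is positive and has a positive limit as $x_1\to0$.
\end{proof}

\section{Estimates for the self-similar barrier}\label{sec:barrier}

Fix an integer $2\le d\le n$ and write $x=(x',z)\in\R^d\times\R^{n-d}$ and $r=|x'|$. We call $\bs u:\R^n\to\Sp^d$ \emph{equivariant} if
\[
\bs u=(\psi\,x',w)
\]
with scalar functions $\psi$ and $w$ of $r$ and $z$. We call it \emph{symmetric} if, in addition, $\psi$ and $w$ depend on $z$ only through $|z|$. These properties express invariance under $O(d)$ and $O(d)\times O(n-d)$, respectively, so the flow preserves them by uniqueness. If $\bs u$ is smooth, then so is $\psi=u_1/x_1$. If $\psi\ge0$, the polar angle $h\in[0,\pi]$ is defined by $\sin h=r\psi$ and $\cos h=w$.

Where $\psi>0$ we use the scalar unknown $Y=2w/\psi$, which equals $2r\cot h$ for $r>0$. Then
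\[
\bs u=\frac{\bs V}{|\bs V|},\qquad\bs V=(2x',Y),\qquad|\bs V|=\frac2\psi .
\]
The potential $e$ drops out of the equation for the quotient $w/u_1$. Thus \eqref{eq:HHHF} implies
\begin{equation}\label{eq:Y}
\del_tY=-|\bs V|\,\G[\bs u],\qquad\text{where}\quad\G[\bs u]=\hl w-w\,\frac{\hl u_1}{u_1}.
\end{equation}
The function $\G[\bs u]$ depends only on $r$ and $z$ and extends continuously to the axis $r=0$. The product $|\bs V|\,\G[\bs u]$ is invariant under dilations. If $x'=(r,0,\dots,0)$ with $r>0$, then
\begin{equation}\label{eq:Gint}
\G[\bs u](x)=\mathrm{p.v.}\int_{\R^n}\Big(\frac{Y(x)}{2r}\,u_1(y)-w(y)\Big)K(x-y)\,dy .
\end{equation}

\begin{lemma}\label{lemma:continuity}
Let $\bs u_j$ and $\bs u$ be equivariant maps such that $\bs u_j\to\bs u$ almost everywhere, and in $C^3$ near a point $x$ with $\psi(x)>0$. If $x_j\to x$, then $\G[\bs u_j](x_j)\to\G[\bs u](x)$.
\end{lemma}

\begin{proof}
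Splitting the singular integral into a near and a far part, we see that $\hl\bs u_j\to\hl\bs u$ in $C^1$ near $x$. If $r>0$, we may assume $x_1=r$, and the claim follows. If $r=0$, we apply the identity $f(x)/x_1=\int_0^1\del_1f(sx_1,x_2,\dots,x_n)\,ds$ to the first components of $\bs u_j$ and $\hl\bs u_j$, which are odd in $x_1$.
\end{proof}

For $\delta>0$, $\ell\ge0$ and $(\ell,r)\ne(0,0)$ we define
\[
B(\ell,r)=\ell-\frac{r^2}{\ell+\delta\sqrt{\ell^2+r^2}},\qquad
\bs p_\ell(x)=\frac{\bs V_\ell}{|\bs V_\ell|},\qquad\bs V_\ell=\big(2x',B(\ell,r)\big).
\]
The field $\bs V_\ell$ does not vanish. It is smooth and homogeneous of degree one in $(\ell,x')$, up to and including $\ell=0$. The function $B$ is strictly decreasing in $r$, and with $L=1+(1+\delta)/\delta^2$ we have
\begin{equation}\label{eq:B}
\ell-\frac{r^2}\ell\le B\le\ell,\qquad B\ge-\frac r\delta,\qquad1\le\del_\ell B\le L .
\end{equation}
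The first two inequalities, for $\ell>0$, are equivalent to \eqref{eq:pinching}. The case $\delta=0$ would give the inverse stereographic projection. For $\delta>0$ the profile stays away from the south pole, which allows it to shrink at a constant speed.

\begin{proposition}\label{prop:barrier}
Suppose that either $\delta$ is sufficiently small depending on $d$, or $d$ is sufficiently large depending on $\delta$. Then there is $c_1>0$ such that
\[
|\bs V_\ell|\,\G[\bs p_\ell]\ge c_1\qquad\text{for all }\ell\ge0\text{ and all }x\text{ with }(\ell,r)\ne(0,0).
\]
\end{proposition}

\begin{proof}
Since $\bs p_\ell$ does not depend on $z$, we may assume $n=d$. By homogeneity and Lemma \ref{lemma:continuity}, it suffices to show $\G[\bs p_\ell](x)>0$ on the compact set $\ell+r=1$. We take $x=(r,0,\dots,0)$ and write $\rho=|y|$.

\subsection*{The case $\delta=0$}
We first show that the inverse stereographic projection $\bs p$ satisfies $\G[\bs p]>0$ everywhere. By scaling we may take $Y=1-\rho^2$ and $|\bs V|=1+\rho^2$. Let $r>0$, $y=x+\eta$ and $t=|\eta|$, and set $a=1+r^2$ and $b=a+t^2$. The bracket in \eqref{eq:Gint} equals
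\begin{equation}\label{eq:stereo}
\frac{a\eta_1/r+t^2}{b+2r\eta_1}=\frac1{2r^2}\Big(a-\frac{ab-2r^2t^2}{b+2r\eta_1}\Big).
\end{equation}
On a great circle of the sphere $|\eta|=t$ we have $\eta_1=\alpha t\cos\vartheta$ for some $\alpha\in[0,1]$. The mean of $(b+2r\eta_1)^{-1}$ over this circle is $(b^2-4r^2\alpha^2t^2)^{-\frac12}$. Its mean over the sphere therefore lies in $(0,1/S]$, where $S^2=b^2-4r^2t^2$. Moreover
\[
a^2S^2-(ab-2r^2t^2)^2=4r^2t^4 .
\]
Hence the spherical mean of \eqref{eq:stereo} is at least
\[
\frac{aS-|ab-2r^2t^2|}{2r^2S}\ge\frac{t^4}{aS^2}\ge\frac{t^4}{ab^2}.
\]
Thus $\G[\bs p](x)\ge\int t^4a^{-1}b^{-2}K(\eta)\,d\eta>0$, and by continuity this also holds for $r=0$.

\subsection*{The case of small $\delta$}
Suppose that there are $\delta_j\to0$ and $\ell_j+r_j=1$ such that the corresponding profiles $\bs p^j=(\psi_jy,w_j)$ satisfy $\G[\bs p^j](x_j)\le0$. We may assume $\ell_j\to\ell$. If $\ell>0$, then $\bs p^j$ converges locally smoothly to an inverse stereographic projection. By Lemma \ref{lemma:continuity} this contradicts the previous case.

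If $\ell=0$, we set $\eps_j=\ell_j+\delta_j$ and may assume $\ell_j/\eps_j\to\theta\in[0,1]$. Locally smoothly in $\{\rho>0\}$ we then have
\[
\eps_jB(\ell_j,\rho)\to-\frac{\rho^2}{\theta+(1-\theta)\rho},\qquad w_j\to-1,\qquad
\frac{p^j_1}{\eps_j}\to2\theta\frac{y_1}{\rho^2}+2(1-\theta)\frac{y_1}\rho .
\]
We also have the integrable majorant $|p^j_1|/\eps_j\lesssim1+1/\rho$. This is clear for $\rho\le4\ell_j$. For $\rho>4\ell_j$ it follows from $|p^j_1|\le2\rho/|B|$ and
\[
|B(\ell_j,\rho)|\ge\frac{\rho^2}{2\big(\ell_j+\delta_j(\ell_j^2+\rho^2)^{\frac12}\big)} .
\]
By dominated convergence and \eqref{eq:power},
\[
\G[\bs p^j](x_j)\to\theta\,c(d,2)+(1-\theta)\,c(d,1)>0,
\]
which is again a contradiction.

\subsection*{The case of large $d$}
Fix $\delta>0$ and write $\bs p_\ell=(p_1,\dots,p_d,w)$. For $\eta=t\zeta$ with $\zeta\in\Sp^{d-1}$, let $\Delta_\eta f(x)=\frac12\big(f(x+\eta)+f(x-\eta)\big)-f(x)$ and
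\[
I=\frac{w(x)}{p_1(x)}\,\Delta_\eta p_1(x)-\Delta_\eta w(x).
\]
This quantity depends only on $\ell$, $r$, $t$ and $\zeta_1$, but not on $d$, and
\[
\G[\bs p_\ell](x)=\gamma_d\int_{\Sp^{d-1}}J(\ell,r,\zeta_1)\,d\zeta,\qquad J=\int_0^\infty I\,\frac{dt}{t^2}.
\]
We claim that $|I|\lesssim\min\{t^2,1\}$ on $\ell+r=1$. For $r\ge\frac12$ this holds since $p_1(x)$ is bounded below and $\bs p_\ell$ is uniformly smooth near $x$. For $r\le\frac12$ the derivatives of $\bs p_\ell$ are bounded on all of $\R^d$. Since $\Delta_\eta p_1(0)=0$, we have
\[
\frac{\Delta_\eta p_1(x)}r=\int_0^1\Delta_\eta\del_1p_1(sx)\,ds .
\]
This proves the claim and also extends $I$ continuously to $r=0$. By dominated convergence, $J$ is continuous on $\{\ell+r=1\}\times[-1,1]$. For $\zeta_1=0$ and $\rho^2=r^2+t^2$ we find
\[
I=\frac{B(\ell,r)-B(\ell,\rho)}{\big(4\rho^2+B(\ell,\rho)^2\big)^{\frac12}}>0 .
\]
Hence $J$ has a positive lower bound for small $|\zeta_1|$. The mean of $\zeta_1^2$ over $\Sp^{d-1}$ is $1/d$, so the integral of $J$ is positive for large $d$.
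\end{proof}

\section{Estimates at points of contact}\label{sec:contact}

The barrier will collapse onto the set
\[
\Sigma=\{x'=0,\ |z|=1\}\quad\text{if }n>d,\qquad\Sigma=\{0\}\quad\text{if }n=d .
\]
Let $D(x)$ be the distance from $x$ to $\Sigma$, and let $\Omega_a=\{D\le a\}$. For $x=(x',z)$ and $y=(y',\tilde z)$ we write
\[
r=|x'|,\quad\rho=|y'|,\quad R=|z|,\quad\tilde R=|\tilde z|,\qquad A=r^2+\rho^2+(R-\tilde R)^2,
\]
with $R=\tilde R=0$ if $n=d$. Let $\vartheta$ be the angle between $x'$ and $y'$, and let $\sigma=A-2r\rho\cos\vartheta$. The mean of $K(x-y)$ over the orbit of $\tilde z$ under $O(n-d)$ is $k(\sigma)$, where
\[
k(\sigma)=\frac{\gamma_n}{|\Sp^N|}\int_{\Sp^N}\big(\sigma+2R\tilde R(1-\zeta_1)\big)^{-\frac{n+1}2}d\zeta,\qquad N=n-d-1 .
\]
For $n=d$ we have $k(\sigma)=\gamma_n\sigma^{-\frac{n+1}2}$. We denote by $\av{\cdot}$ the mean over the orbit of $y'$, that is, the mean with respect to $\sin^{d-2}\vartheta\,d\vartheta$. For $y$ outside the orbit of $x$ we define
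\begin{equation}\label{eq:kappa}
\kappa(x,y)=\frac{\av{k\cos\vartheta}}{r\av k}=-\frac{2\rho}{d-1}\,\frac{\av{k'\sin^2\vartheta}}{\av k}.
\end{equation}
The second expression follows by integration by parts and defines $\kappa$ also for $r=0$.

\begin{lemma}\label{lemma:kernel}
We have $0\le\kappa\lesssim\rho/A$ and $r\kappa\le1$. There is $C_0\ge0$ such that
\begin{equation}\label{eq:sharp}
\kappa\le\frac{2\rho}A\,(1+C_0A)\qquad\text{for }x,y\in\Omega_{1/2}.
\end{equation}
If $n=d$, then \eqref{eq:sharp} holds with $C_0=0$ for all $x$ and $y$.
\end{lemma}

\begin{proof}
The first bound follows from $0\le-\sigma k'\le\frac{n+1}2k$ and $\sigma\ge\frac12A\sin^2\vartheta$. The second is immediate from \eqref{eq:kappa}.

For \eqref{eq:sharp} we use that
\begin{equation}\label{eq:logderivative}
-\sigma k'\le(d+C\sigma)\,k .
\end{equation}
If $n\le d+1$, this holds with $C=0$ for all $\sigma$, since $\frac{n+1}2\le\frac{d+2}2\le d$. If $n\ge d+2$, it holds for $x,y\in\Omega_{1/2}$ by Lemma \ref{lemma:sphere}, since $\frac{n+1}2-\frac N2=\frac{d+2}2\le d$. By \eqref{eq:logderivative} we have $(\sigma^dk)'\ge-C\sigma^dk$. Now observe that
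\[
\frac d{d\vartheta}\Big(\frac{\sin\vartheta}\sigma\Big)^{d-1}=(d-1)\,\frac{A\cos\vartheta-2r\rho}{\sigma^d}\,\sin^{d-2}\vartheta .
\]
Integrating by parts and using $\sigma\le2A$, we obtain
\[
\av{(A\cos\vartheta-2r\rho)\,k}=-\frac{2r\rho}{d-1}\av{\sigma^{1-d}(\sigma^dk)'\sin^2\vartheta}\le4CA\,r\rho\av k .
\]
This is \eqref{eq:sharp} with $C_0=2C$ for $r>0$. The case $r=0$ follows by continuity.
\end{proof}

We fix a smooth function $\phi$ of $r$ and $|z|$ that equals $32D^2$ on $\Omega_{3/4}$, is positive outside $\Sigma$, and is constant outside $\Omega_{7/8}$. Given a positive function $\ell$, we consider the modulated barrier
\[
\bs p(x)=\bs p_{\ell(x)}(x),\qquad\bar Y(x)=B(\ell(x),r),
\]
with polar angle $\bar h$. The next proposition replaces the comparison principle.

\begin{proposition}\label{prop:contact}
Let $\bs u$ be a smooth symmetric map with bounded derivatives and $\psi\ge0$.

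{\rm(a)} Let $\ell=\alpha+\beta\phi$ with $0<\alpha\le1$ and $1\le\beta\le2$. Suppose that $\psi>0$ and $Y\le\bar Y$ on $\Omega_{1/2}$, and that $Y(x)=\bar Y(x)$ for some $x\in\Omega_{1/4}$. Then
\[
\G[\bs u](x)\ge\G[\bs p](x)-C_1,
\]
where $C_1$ does not depend on $\bs u$, $x$, $\alpha$ or $\beta$.

{\rm(b)} Let $n=d$ and let $\ell>0$ be constant. Suppose that $\psi>0$ and $Y\le\bar Y$ on $\R^n$, and that $Y(x)=\bar Y(x)$. Then $\G[\bs u](x)\ge\G[\bs p](x)$.
\end{proposition}

\begin{proof}
We express the difference as a convergent integral and then bound the integrand from below.

\subsection*{The integral identity}
We claim that
\begin{equation}\label{eq:difference}
\G[\bs u](x)-\G[\bs p](x)=\int_{\R^n}\big[F(h(y))-F(\bar h(y))\big]K(x-y)\,dy,
\end{equation}
where
\[
F(s)=\theta\sin s-\cos s,\qquad\theta=\tfrac12\,\kappa(x,y)\,\bar Y(x).
\]
The function $Y-\bar Y$ has an interior maximum equal to zero at $x$. Hence $\bs u-\bs p=O(|x-y|^2)$, and the singular integral for $\hl(\bs u-\bs p)(x)$ converges absolutely. If $r>0$, we subtract the two instances of \eqref{eq:Gint}. We have $u_1-p_1=g\cos\vartheta$ with the invariant function $g=\sin h-\sin\bar h$. Averaging over orbits replaces $\cos\vartheta$ by $r\kappa$, which gives \eqref{eq:difference}.

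If $r=0$, then $f=u_1-p_1=g\,y_1/\rho$ vanishes to third order at $x$. Integrating by parts and averaging over orbits, we get
\[
\del_1\hl f(x)=\int_{\R^n}f(y)\,\del_{y_1}K(x-y)\,dy=\int_{\R^n}g\,\frac{2\rho}d\,k'(A)\,dy .
\]
By \eqref{eq:kappa} the last integral equals $-\int g\,\kappa\,K(x-y)\,dy$. This gives \eqref{eq:difference} also on the axis.

\subsection*{A pointwise bound}
Let $y$ be a point with $\rho>0$ and $Y(y)\le\bar Y(y)$, so that $\bar h\le h\le\pi$ at $y$. Set
\[
X_1=\frac{\kappa\,\rho\,\ell(x)}{2\,\ell(y)},\qquad X_2=\frac{\kappa\,r^2\,\ell(y)}{4\rho\,\ell(x)} .
\]
We claim that
\begin{equation}\label{eq:pointwise}
F(h)-F(\bar h)\ge-2\,(X_1-1)_+\qquad\text{whenever }X_2\le1 .
\end{equation}
If $\theta\ge0$, then $F$ first increases and then decreases on $[0,\pi]$. Therefore $F(h)\ge\min\{F(\bar h),F(\pi)\}$. Moreover
\[
F(\bar h)-F(\pi)=(1+\cos\bar h)\Big(\theta\tan\frac{\bar h}2-1\Big).
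\]
By \eqref{eq:B} we have $\tan\frac{\bar h}2\le\rho/\ell(y)$ and $\bar Y(x)\le\ell(x)$. Thus $\theta\tan\frac{\bar h}2\le X_1$, and \eqref{eq:pointwise} follows.

If $\theta<0$, we use \eqref{eq:B} in the form $\cot\bar h\le\ell(y)/(2\rho)$ and $|\bar Y(x)|\le r^2/\ell(x)$. This gives $|\theta|\cot\bar h\le X_2\le1$. Hence $F'(s)=(1-|\theta|\cot s)\sin s\ge0$ for $\bar h\le s<\pi$, and so $F(h)\ge F(\bar h)$.

\subsection*{The case of constant $\ell$}
In case (b), Lemma \ref{lemma:kernel} yields $X_1\le\rho^2/A\le1$ and $X_2\le r^2/(2A)\le1$ for almost every $y$. Thus the integrand in \eqref{eq:difference} is nonnegative.

\subsection*{The case of variable $\ell$}
In case (a), the quadratic growth of $\ell$ gives
\begin{equation}\label{eq:quadratic}
\rho^2\ell(x)\le A\,\ell(y)\quad\text{and}\quad r^2\ell(y)\le A\,\ell(x)\qquad\text{for }y\in\Omega_{1/2}.
\end{equation}
By symmetry it suffices to check the first inequality. Since $\rho^2\le A$, this amounts to $\rho^2D(x)^2\le A\,D(y)^2$. That is clear if $n=d$. Otherwise let $Z=R-1$ and $\tilde Z=\tilde R-1$. By the Cauchy-Schwarz inequality,
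\[
\rho^2Z^2=\big(\rho\,(Z-\tilde Z)+\tilde Z\rho\big)^2\le D(y)^2\big((Z-\tilde Z)^2+\rho^2\big),
\]
and we add $\rho^2r^2\le D(y)^2r^2$.

Fix $0<A_0\le\frac1{16}$ with $C_0A_0\le1$. We distinguish three regions.

First let $|x-y|\le r/10$. Then $y\in\Omega_{1/2}$, and both $\rho/r$ and $D(y)/D(x)$ lie in $[0.9,1.1]$. Hence $\ell(y)/\ell(x)\in[0.81,1.21]$. Since $r\kappa\le1$, we get $X_1,X_2\le1$. By \eqref{eq:pointwise} the integrand is nonnegative.

Next let $|x-y|>r/10$ and $A\le A_0$. Note that $|x-y|>r/10$ implies $A\lesssim|x-y|^2$. Since $|D(x)-D(y)|\le\sqrt A$, we again have $y\in\Omega_{1/2}$. By \eqref{eq:sharp} and \eqref{eq:quadratic},
\[
X_1\le1+C_0A,\qquad X_2\le\tfrac12(1+C_0A)\le1 .
\]
Thus $F(h)-F(\bar h)\ge-2C_0A$.

Finally let $|x-y|>r/10$ and $A>A_0$. Then $|x-y|\gtrsim1$. The bounds $\kappa\lesssim\rho/A$ and $|\bar Y(x)|\le\ell(x)+r/\delta$ show that $|\theta|\lesssim1$. So $F$ is bounded, and no ordering of $h$ and $\bar h$ is needed.

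In all three regions we have $F(h)-F(\bar h)\ge-C\min\{|x-y|^2,1\}$. This is integrable against $K(x-y)$, which proves (a).
\end{proof}

\section{Proof of the main results}\label{sec:proof}

Let $d$ and $\delta$ be as in Proposition \ref{prop:barrier}, and set $c=\min\{1,c_1/(2L)\}$.

\subsection*{Proof of Theorem \ref{thm:degree}}
We take $d=n$ and $\delta$ small, and suppose that $T^*=\infty$. By Lemma \ref{lemma:linear} we have $\psi>0$ for $t>0$. By continuity in time, $w(0,t)=1$. Moreover $\bs u\to Q$ as $r\to\infty$, uniformly on compact time intervals. Therefore $Y<-r/\delta\le B(\ell,r)$ for large $r$ and all $\ell$, uniformly on compact subintervals of $(0,\infty)$. Together with \eqref{eq:B} this shows that $Y(\cdot,1)<B(\ell_0,r)$ on $\R^n$ if $\ell_0$ is large.

Let $\ell(t)=\ell_0-c(t-1)$ and $\bar Y=B(\ell(t),r)$. At the origin $Y=2/\psi$ is positive and continuous in time, while $\bar Y=\ell(t)$ reaches zero. So there is a first time, with $\ell(t)>0$, at which $Y=\bar Y$ at some point. There \eqref{eq:Y} and Propositions \ref{prop:contact}(b) and \ref{prop:barrier} give
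\[
-\frac{c_1}2\le\del_t\bar Y\le\del_tY=-|\bs V|\,\G[\bs u]\le-c_1,
\]
which is impossible. \qed

\subsection*{Proof of Theorem \ref{thm:blowup} and Theorem \ref{thm:hemisphere}(ii)}
For Theorem \ref{thm:blowup} we take $d=2$ and $\delta$ small. For Theorem \ref{thm:hemisphere}(ii) we take $\delta=1/(2\eps)$ and $d=d_0$ large. Solutions with values in a great sphere $\Sp^d\subset\Sp^m$ are solutions with values in $\Sp^m$. We may therefore assume that $m=d$ and that $Q$ is the north pole. By scaling, it suffices to find one smooth map $\bs u_0$ that equals $Q$ outside a ball and satisfies $\bs u_0\cdot Q\ge-1/(2\delta)$ and $T^*<\infty$. Then \eqref{eq:serrin} follows from Proposition \ref{prop:local}.

For a parameter $T\in(0,1]$ and $0\le t<T$ we let
\[
\ell(x,t)=c\,(T-t)+\Big(1+\frac tT\Big)\phi(x),\qquad\bar Y=B(\ell,r).
\]
By \eqref{eq:B},
\begin{equation}\label{eq:speed}
\del_t\bar Y\ge\frac\phi T-\frac{c_1}2 .
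\end{equation}
Let $\chi$ be a smooth function of $r$ and $|z|$ with $0\le\chi\le1$, equal to one on $\Omega_{1/2}$ and supported in the interior of $\Omega_{3/4}$. We define
\[
\bs u_0=\frac{\bs V_0}{|\bs V_0|},\qquad\bs V_0=\Big(2\chi x',\ B\big(\tfrac14\ell(x,0),r\big)\Big)\qquad\text{on }\Omega_{3/4},
\]
and $\bs u_0=Q$ elsewhere. For $\frac14\le D\le\frac34$ we have $\phi\ge8r$, so the last component of $\bs V_0$ is positive there. Hence $\bs u_0$ is smooth and symmetric, with $\psi\ge0$. By \eqref{eq:B} it satisfies $\bs u_0\cdot Q\ge-1/(2\delta)$, and $Y<\bar Y$ on $\Omega_{1/2}$ at $t=0$. By Lemma \ref{lemma:linear}, the solution has $\psi>0$ on $\Omega_{1/2}$ for as long as it exists. We shall show that $T^*\le T$ for small $T$.

We first exclude contact in the collar $\Gamma=\{\frac14\le D\le\frac12\}$. There we have $2\le\phi\le8$ and $r\le\phi/8$, so that
\[
\bar Y\ge\phi-\frac{r^2}\phi\ge\frac{63}{64}\,\phi,\qquad\frac2{\psi(\cdot,0)}=|\bs V_0|\le2r+\frac{\phi+1}4\le\frac58\,\phi .
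\]
The maps $\bs u_0$ are bounded in $C^3(\{D\ge\frac1{16}\})$ uniformly in $T$. Hence $S_t\bs u_0-\bs u_0=O(t)$ in $C^1(\{D\ge\frac18\})$, uniformly in $T$. For $r\ge\frac18$ we divide this estimate by $r$. For $r<\frac18$ we integrate its gradient along the segment to the axis, which lies in $\{D\ge\frac18\}$. With Lemma \ref{lemma:linear} we obtain
\[
\psi(\cdot,t)\ge\psi(\cdot,0)-Ct\ge\frac3\phi\qquad\text{on }\Gamma
\]
for $t<\min\{T,T^*\}$, provided that $T$ is small. Therefore $Y\le2/\psi\le\frac23\phi<\bar Y$ on $\Gamma$.

Now suppose that $T^*>T$ along a sequence $T=T_j\to0$. On $\Sigma$ the function $Y=2/\psi$ is positive and continuous up to time $T_j$, whereas $\bar Y=c\,(T_j-t)$ tends to zero. So there is a first time $t_j\in(0,T_j)$ at which $Y=\bar Y$ at some point $x_j\in\Omega_{1/2}$. By the collar estimate, $x_j\in\Omega_{1/4}$. At this point $\del_t\bar Y\le\del_tY$. Let $\bs p^j$ be the modulated barrier at time $t_j$, and let $v_j$ be the value of $|\bs V|$ at $(x_j,t_j)$. By \eqref{eq:Y}, \eqref{eq:speed} and Proposition \ref{prop:contact}(a),
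\begin{equation}\label{eq:contradiction}
v_j\,\G[\bs p^j](x_j)+\frac{\phi(x_j)}{T_j}\le\frac{c_1}2+C_1v_j .
\end{equation}
By \eqref{eq:B} we have $v_j\lesssim\mu_j$, where $\mu_j=\ell(x_j,t_j)+|x_j'|$. Passing to a subsequence, we may assume that $x_j\to x_*$ and that $t_j/T_j$ converges.

If $x_*\notin\Sigma$, then $\bs p^j$ converges almost everywhere, and smoothly near $x_*$. By Lemma \ref{lemma:continuity} the first term in \eqref{eq:contradiction} is bounded. So is the right-hand side, while the second term tends to infinity. This is a contradiction.

If $x_*\in\Sigma$, then $\mu_j\to0$. We rescale by setting
\[
\hat\ell_j(y)=\frac1{\mu_j}\,\ell\big(\mu_jy',z_j+\mu_j\tilde z,t_j\big),\qquad\hat x_j=\Big(\frac{x_j'}{\mu_j},0\Big).
\]
By homogeneity, the rescaled barrier is the equivariant map $y\mapsto\bs p_{\hat\ell_j(y)}(y)$, and $\hat\ell_j(\hat x_j)+|\hat x_j|=1$. Since $\nabla\phi(x_*)=0$, all derivatives of $\hat\ell_j$ tend to zero locally uniformly. Along a subsequence, $\hat x_j\to\hat x$ and $\hat\ell_j$ converges to a constant $\hat\ell\ge0$ with $\hat\ell+|\hat x|=1$. The rescaled barriers thus converge to $\bs p_{\hat\ell}$ almost everywhere, and smoothly near $\hat x$. By dilation invariance, Lemma \ref{lemma:continuity} and Proposition \ref{prop:barrier},
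\[
v_j\,\G[\bs p^j](x_j)\to\big(|\bs V_{\hat\ell}|\,\G[\bs p_{\hat\ell}]\big)(\hat x)\ge c_1 .
\]
Since $v_j\to0$, this contradicts \eqref{eq:contradiction}. \qed

\subsection*{Proof of Theorem \ref{thm:hemisphere}(i)}
Let $w=\bs u\cdot Q$ and fix $t_0\in(0,T^*)$. The function $S_{t_0}w(0)$ is positive and continuous, and it tends to one at infinity. So it has a positive lower bound. By Lemma \ref{lemma:linear}, the same lower bound holds for $w(t)$ for all $t\ge t_0$. Let $\bs f=\del_j\bs u$ and choose $M$ such that $|\bs f|\le Mw$ at time $t_0$. We claim that this inequality persists.

Let $t_1\in(t_0,T^*)$, let $\Lambda$ exceed the supremum of $e$ on $\R^n\times[t_0,t_1]$, and let $\eps>0$. Suppose that $|\bs f|-Mw-\eps\exp(\Lambda t)$ is not negative throughout $\R^n\times[t_0,t_1]$. Since $\bs f$ tends to zero at infinity, there is a first time at which this function vanishes at some point. Let $\bs\xi$ be the value of $\bs f/|\bs f|$ there, and let
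\[
g=\bs\xi\cdot\bs f-Mw-\eps\exp(\Lambda t).
\]
Then $g\le0$ up to this time, with equality at the point in question. At that point we also have $\bs\xi\cdot\bs u=0$, so \eqref{eq:derivative} gives
\[
0\le\del_tg+\hl g=(e-\Lambda)\,\eps\exp(\Lambda t)<0,
\]
which is impossible. Letting $\eps\to0$, we find $|\bs f|\le Mw\le M$. Hence $\nabla\bs u$ is bounded, and $T^*=\infty$ by Proposition \ref{prop:local}. Finally, since $|\bs u-Q|^2=2(1-w)$, Lemma \ref{lemma:linear} yields
\[
|\bs u(t)-Q|^2\le S_t|\bs u_0-Q|^2\le\gamma_nt^{-n}\|\bs u_0-Q\|_{L^2}^2 ,
\]
which is the decay estimate. \qed

\setcounter{equation}{0}
\renewcommand\theequation{A.\arabic{equation}}

\appendix
\section{}\label{appendix}

We record the inequalities and formulas used above. Let $s>\frac n2+1$ be an integer and let $\tau_\eta f=f(\cdot+\eta)-f$. We have $\|\tau_\eta f\|_{L^\infty}\lesssim\min\{|\eta|,1\}\|f\|_{W^{1,\infty}}$ and $\|\tau_\eta f\|_{H^s}\lesssim\min\{|\eta|^{\frac12},1\}\|f\|_{H^{s+\frac12}}$. Moser's product estimate therefore gives
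\begin{equation}\label{eq:product}
\int_{\R^n}\|\tau_\eta f\;\tau_\eta g\|_{H^s}K(\eta)\,d\eta\lesssim\|f\|_{W^{1,\infty}}\|g\|_{H^{s+\frac12}}+\|g\|_{W^{1,\infty}}\|f\|_{H^{s+\frac12}} .
\end{equation}
The embedding $\dot H^{\frac14}\subset L^{\frac{4n}{2n-1}}$ and interpolation yield
\begin{equation}\label{eq:GN}
\int_{\R^n}|f|\,g^2\,dx\le\|f\|_{L^{2n}}\|g\|_{L^{\frac{4n}{2n-1}}}^2\lesssim\|f\|_{L^{2n}}\|g\|_{L^2}\|g\|_{\dot H^{\frac12}},
\end{equation}
see also the appendix of \cite{MS}. For vectors $\bs a,\bs b$ and $p\ge2$ we have
\[
(\bs a-\bs b)\cdot\big(|\bs a|^{p-2}\bs a-|\bs b|^{p-2}\bs b\big)\ge\big(|\bs a|-|\bs b|\big)\big(|\bs a|^{p-1}-|\bs b|^{p-1}\big)\ge c_p\big(|\bs a|^{\frac p2}-|\bs b|^{\frac p2}\big)^2
\]
with $c_p>0$. This implies the Stroock-Varopoulos inequality
\begin{equation}\label{eq:SV}
\int_{\R^n}|\bs f|^{p-2}\bs f\cdot\hl\bs f\,dx\ge c_p\big\||\bs f|^{\frac p2}\big\|_{\dot H^{\frac12}}^2 .
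\end{equation}
The classical formula for the Fourier transform of a homogeneous function \cite[Chapter IV]{SteinWeiss} gives, for $y\in\R^d\setminus\{0\}$ and $0<\gamma<d+1$,
\begin{equation}\label{eq:power}
\hl\frac{y_1}{|y|^\gamma}=c(d,\gamma)\,\frac{y_1}{|y|^{\gamma+1}},\qquad
c(d,\gamma)=2\,\frac{\Gamma\big(\frac{\gamma+1}2\big)\,\Gamma\big(\frac{d+2-\gamma}2\big)}{\Gamma\big(\frac\gamma2\big)\,\Gamma\big(\frac{d+1-\gamma}2\big)}>0 .
\end{equation}

The last lemma says that averaging over an $N$-sphere lowers the exponent of the kernel by $\frac N2$, up to an error of order $\sigma$.

\begin{lemma}\label{lemma:sphere}
Let $N\ge1$, $q>\frac N2+1$ and $\frac12\le\nu\le\frac92$, and let
\[
k(\sigma)=\int_{\Sp^N}\big(\sigma+\nu(1-\zeta_1)\big)^{-q}\,d\zeta .
\]
Then $-\sigma k'(\sigma)\le\big(q-\frac N2+C\sigma\big)k(\sigma)$ for $0<\sigma\le3$, with $C=C(N,q)$.
\end{lemma}

\begin{proof}
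Let $s=1-\zeta_1$ and $P=\sigma+\nu s$. On $\Sp^N$ we have $\Delta\zeta_1=-N\zeta_1$ and $|\nabla\zeta_1|^2=s(2-s)$. Integration by parts gives
\[
N\int_{\Sp^N}(1-s)P^{-q}\,d\zeta=q\int_{\Sp^N}\nu s(2-s)P^{-q-1}\,d\zeta\le2q\int_{\Sp^N}\nu s\,P^{-q-1}\,d\zeta .
\]
Therefore
\[
-\sigma k'=qk-q\int_{\Sp^N}\nu s\,P^{-q-1}\,d\zeta\le\Big(q-\frac N2\Big)k+\frac N{2\nu}\int_{\Sp^N}P^{1-q}\,d\zeta .
\]
For $a>\frac N2$ and $0<\sigma\le3$, the integral of $P^{-a}$ over $\Sp^N$ is comparable to $\sigma^{\frac N2-a}$. Taking $a=q-1$ and $a=q$ shows that the last term is at most $C\sigma k$.
\end{proof}

\end{document}
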